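# Gomory–Hu Trees of Weighted Hypergraphs in Almost-Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute an exact Gomory–Hu tree of a hypergraph of total size $p$ in randomized time $p^{1+o(1)}$. The rank is arbitrary and the weights are polynomially bounded integers. The previous bound for weighted hypergraphs was quadratic, even for sparse inputs. As a consequence, all-pairs element connectivity with capacities on edges and non-terminal vertices is computable in almost-linear time. The algorithm is a black-box reduction to maximum flow. It uses no tree packing, expander decomposition or dynamic shortest paths, so it also gives a short new proof of the almost-linear bound for graphs.

## 1. Introduction

Let $H=(V,E,w)$ be a hypergraph with $n$ vertices and size $p=n+\sum_{e}|e|$. Weights are positive integers bounded by a polynomial in $p$. A set $X$ *splits* another set if that set meets both $X$ and $V\setminus X$. The cut value $\delta(X)$ is the total weight of the hyperedges split by $X$.

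A *Gomory–Hu tree* for terminals $U\subseteq V$ is a weighted tree on $U$, together with a map $V\to U$ fixing $U$, with the following property. For any two terminals, delete a lightest edge on the tree path between them. The preimage of either side is then a minimum cut between the two terminals, and its value is the weight of the deleted edge.

### Previous work

Gomory and Hu [GH61] construct the tree with $n-1$ minimum cut computations. Their method works for every symmetric submodular function [GR95], and hence for hypergraphs.

For weighted graphs, Zhang [Zha21] and Abboud et al. [AKL+22] obtained $\tilde O(n^2)$ time. Abboud, Li, Panigrahi and Saranurak [ALPS23] obtained $m^{1+o(1)}$ time for $m$ edges, and this was derandomized in [AKL+25]. All these algorithms sample or construct *guide trees*, which cross a given near-minimum cut $O(1)$ times. Hypergraphs have no such trees in general: one heavy hyperedge containing all vertices makes every cut near-minimum.

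Beyond graphs, the following was known.

- For element connectivity, a special case of hypergraph connectivity, Pettie, Saranurak and Yin [PSY22] compute a $(1+\varepsilon)$-approximate tree with $\tilde O(1/\varepsilon)$ maximum flows. Huang, Long, Saranurak and Wang [HLSW23] conjectured that an exact tree can be computed in almost-linear time.
- A preprint of Probst Gutenberg, Kyng, Yuan and Yuan [GKYY25] states a reduction to polylogarithmically many maximum flows for *unweighted* hypergraphs. This includes element connectivity with unit capacities. With weights, its instances have total size $\tilde O(n^2)$ already for graphs.
- A query bound for symmetric submodular functions is derived from that reduction in [KK25]. It controls the number of vertices in the subproblems, but not the number of hyperedges.

We do not use these results. For weighted hypergraphs of size $p=O(n)$, we know of no previous bound better than $n^{2+o(1)}$.

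### Results

The *cost* of an algorithm is the total number of arcs in its maximum flow calls, plus its running time outside these calls. Put
$$\Lambda=\exp\!\big(O(\log^{2/3}p\,(\log\log p)^{1/3})\big).$$

**Theorem 1.** A Gomory–Hu tree of a weighted hypergraph, for any terminal set, can be computed with high probability at cost $p\Lambda$. With almost-linear maximum flow [CKL+22, vdB+23], the running time is $p^{1+o(1)}$.

Now consider a graph with terminals $U$ and polynomially bounded integer capacities on its edges and non-terminal vertices. The *element connectivity* of two terminals is the least total capacity of edges and non-terminal vertices whose removal separates them.

**Corollary 2.** An exact Gomory–Hu tree for capacitated element connectivity in an $m$-edge graph can be computed with high probability in time $m^{1+o(1)}$.

This proves the conjecture of [HLSW23], and does so with capacities.

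Our main subroutine solves the *ordered cuts* problem of Kolmogorov [Kol22]. For graphs, he solved it with $O(n)$ maximum flows for an arbitrary order, and with the equivalent of $O(n^{0.585})$ for a random order.

**Theorem 3.** Given a weighted hypergraph and any linear order on its vertices, one can compute, for every vertex $u$, a minimum cut separating $u$ from all later vertices. The cuts are returned as a laminar family. The algorithm succeeds with high probability and has cost $p\Lambda$.

### Overview

Suppose the terminals are arranged in groups, and the cut of $u$ splits no group except its own. We contract the groups and solve the smaller problem. Its solution divides the hypergraph into one cell per group, and the cut of $u$ can be found inside its cell (Section 3). This recursion tolerates polylogarithmically many split groups, because we can discard groups at random.

The main task is to find the groups (Section 4). We merge terminals along random flow paths. Merging can fail because many terminals share the same hyperedges. However, a cut containing few of those terminals cannot contain much of the shared weight, so we can suspend these hyperedges and continue at a lighter scale. Cuts containing many terminals are handled by a preliminary division into layers.

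Several ingredients are borrowed. Separating terminals by binary labels comes from the isolating cuts lemma [LP20, AKT21]. Our hubs resemble the spiders of [KR95]. Section 5 adapts to hypergraphs the random pivots of [BHKP07, AKT20] and the sampling arguments of [LP21, Kol22].

## 2. Preliminaries

Throughout, $p$ is the size of the original input and $p'$ is the size of the current instance. Fix
$$\ell=\lceil c_0\log p\rceil,\qquad d=\big\lceil(\log p/\log\log p)^{1/3}\big\rceil,\qquad g=\ell^{18d},\qquad \Gamma=g^{9d},$$
where $c_0$ is a sufficiently large constant. Each failure event below has probability $e^{-\Omega(\ell)}$ and there are polynomially many, so we take a union bound without further comment.

Write $E[X]$ for the hyperedges contained in $X$, and $\delta_{E'}$ for the cut function of $E'\subseteq E$. Cut functions are symmetric and submodular. They are therefore also posimodular:
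$$\delta(X)+\delta(Y)\ge\delta(X\setminus Y)+\delta(Y\setminus X).$$

**Flows.** We use Lawler's network [Law73]. A hyperedge $e$ becomes an arc $e^-\to e^+$ of capacity $w_e$, with infinite arcs $v\to e^-$ and $e^+\to v$ for $v\in e$. A flow decomposes into weighted paths, of total weight at most $w_e$ through each $e$. Dynamic trees list the weight, start and last arc of every path in near-linear time [ST83]. Our algorithm needs nothing else about the paths.

**Tight sets.** A set $X\supseteq S$ is *$S$-tight* if $\delta(Y)>\delta(X)$ whenever $S\subseteq Y\subsetneq X$. For $S\subseteq R$, the minimizers of $\delta$ over $S\subseteq X\subseteq R$ are closed under intersection. The smallest one, denoted $\operatorname{cl}(S,R)$, is $S$-tight and can be found by one maximum flow.

**Lemma 4.** Let $X$ be $S$-tight and let $X'$ be $S'$-tight.

- (a) If $S\subseteq Y$, then $\delta(X\cup Y)\le\delta(Y)$, strictly unless $X\subseteq Y$. In particular, if a set $Y=\operatorname{cl}(\cdot,R)$ contains $S$ and $X\subseteq R$, then $X\subseteq Y$.
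- (b) $X\cup X'$ is $(S\cup S')$-tight.
- (c) If $S\cap X'=S'\cap X=\emptyset$, then $X\cap X'=\emptyset$.

*Proof.* For (a), we have $\delta(X\cap Y)\ge\delta(X)$, strictly unless $X\subseteq Y$. Now apply submodularity. For (b), apply (a) twice. If (c) failed, then $\delta(X\setminus X')>\delta(X)$ and $\delta(X'\setminus X)>\delta(X')$, contradicting posimodularity. ∎

The next lemma shows that tightness survives the removal of hyperedges, except for those inside the tight set.

**Lemma 5.** Let $C$ be $\{u\}$-tight, $u\in Z$, and $E'\subseteq E$. Then
$$\delta_{E'}(C\cup Z)\le\delta_{E'}(Z)+w(E[C]\setminus E'),$$
strictly unless $C\subseteq Z$.

*Proof.* Let $E''=E\setminus E'$. Submodularity and then tightness give
$$\delta_{E'}(C\cup Z)-\delta_{E'}(Z)\le\delta_{E'}(C)-\delta_{E'}(C\cap Z)\le\delta_{E''}(C\cap Z)-\delta_{E''}(C).$$
The second inequality is strict unless $C\subseteq Z$. A hyperedge split by $C\cap Z$ but not by $C$ lies inside $C$. ∎

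**Cells.** Represent a laminar family by a rooted tree with leaf set $V$ and $O(|V|)$ nodes. The *cell* of a member $P$ is obtained by contracting each child of $P$, and contracting $V\setminus P$ to an *outside vertex*.

**Lemma 6.** The cut values of all members, and all cells, can be computed in time $O(p'\ell)$. The cells have total size $O(p')$.

*Proof.* Sort each hyperedge $e$ in depth-first order. Put $+w_e$ at each of its vertices, $-w_e$ at the lowest common ancestor of each consecutive pair, and $-w_e$ at the lowest common ancestor of all of $e$. Subtree sums give the cut values.

Write $e$ explicitly in the cells where it meets at least two children. These are the branching nodes of the subtree spanned by $e$, so these images have total size $O(|e|)$. Every other nontrivial image joins one child to the outside vertex. Merge those into one edge per child. Its weight is the child's cut value minus the weight of the explicit hyperedges containing the child. ∎

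## 3. Ordered cuts

An instance consists of a hypergraph, a linear order on **all** its vertices, and a set $K$ of $k$ terminals. Write $V_{\le u}=\{v:v\le u\}$. For every $u\in K$ we want
$$C_u=\operatorname{cl}(\{u\},V_{\le u}).$$
This set does not depend on $K$. If $v<u$, Lemma 4 shows that $C_v\subseteq C_u$ when $v\in C_u$, and that the two sets are disjoint otherwise. We can thus represent the answer by a forest: the parent of $x$ is the first terminal $u>x$ with $x\in C_u$.

A *grouping* is a family of disjoint nonempty subsets of $K$, which need not cover $K$. It is *good for $u$* if $u$ belongs to a group and $C_u$ splits no other group.

**Proposition 7.** Suppose $k\ge\Gamma^3$. At cost $\Gamma^3p'$ one can find a pair $(a,b)\in\{(g,\ell^6),(\Gamma,g^3)\}$, a set $K'\subseteq K$, and at most $b$ groupings, such that with high probability:

1. $|K'|\ge k/b$;
2. each grouping has at most $k/a$ groups, each of size at most $k/a$;
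3. for every $u\in K'$, one of the groupings is good for $u$.

We prove this in Section 4 and use it now.

Given a grouping, form the *coarse instance*: contract each group $Q$ to a terminal placed at position $\max Q$. These are its only terminals. Let $P_Q\subseteq V$ be the ordered cut of $Q$ in the coarse instance, with the contractions undone. The sets $P_Q$ are laminar.

The *fine instance* of $Q$ is the cell of $P_Q$ with terminal set $Q$. A contracted child is placed at the position of its last vertex. The outside vertex comes last.

**Lemma 8.** If the grouping is good for $u\in Q$, then the ordered cut of $u$ in the fine instance of $Q$ is $C_u$.

*Proof.* Write $C=C_u$. The set $C\cup P_Q$ splits no group and lies in $V_{\le\max Q}$. It is thus feasible for $Q$ in the coarse instance, and Lemma 4(a) gives $C\subseteq P_Q$.

Let $P'=P_{Q'}$ be a child of $P_Q$. It is disjoint from $Q$, so neither $P'\cap C$ nor $P'\setminus C$ splits a group. There are two cases.

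- Suppose $Q'\subseteq C$. Then $P'\subseteq V_{\le u}$. If $P'\not\subseteq C$, tightness in the coarse instance gives $\delta(P'\cap C)>\delta(P')$. Then $\delta(C\cup P')<\delta(C)$, a contradiction.
- Suppose $Q'\cap C=\emptyset$. Then $\delta(P'\setminus C)\ge\delta(P')$, so posimodularity gives $\delta(C\setminus P')\le\delta(C)$. Since $u\notin P'$ and $C$ is tight, $C\cap P'=\emptyset$.

So $C$ is feasible in the fine instance. Conversely, every feasible set there expands to a feasible set of the same value in the original instance. ∎

**Proof of Theorem 3.** If $k<\Gamma^3$, use one maximum flow per terminal. Otherwise apply Proposition 7. For each grouping, recursively solve the coarse instance and then all the fine instances.

This gives feasible candidates for each $u\in K'$, and by Lemma 8 one of them is $C_u$. We identify it as the candidate of least value, breaking ties by least cardinality. The candidates from one grouping form a laminar family together with the sets $P_Q$. Tree traversals therefore give their values and sizes and, for each vertex $x$, the first $u>x$ whose winning candidate contains $x$. Finally, recurse on the same hypergraph with terminals $K\setminus K'$, and give each vertex the first of its proposed parents.

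Let $t(k)p'$ bound the cost for at most $k$ terminals. By Lemma 6, for a constant $c$,
$$t(k)\le 2\Gamma^3+\max_{(a,b)}\big[t((1-1/b)k)+cb\,t(k/a)\big].$$
Both pairs satisfy $a=b^{3d}$, $b\ge2cd$ and $\Gamma\ge4bd$. We claim that $t(k)\le\Gamma^4k^{1/d}$. This holds in the base case. Inductively, the right side is at most
$$\Gamma^4k^{1/d}\Big(\frac1{2bd}+1-\frac1{bd}+\frac c{b^2}\Big)\le\Gamma^4k^{1/d}.$$
Finally, $\Gamma^4p^{1/d}=\exp\big(O(d^2\log\ell+(\log p)/d)\big)\le\Lambda$. ∎

## 4. Finding the groups

We now prove Proposition 7. Set
$$s=128\ell g,\qquad I=s\ell,\qquad q=\lfloor k/(3g^2)\rfloor.$$
Since $k\ge\Gamma^3\ge g^{27}$ and $I\le g^2$,
$$3q/8-s\ge2I,\qquad 4I^3k\le q^2. \tag{1}$$
Sections 4.1–4.4 are deterministic.

### 4.1 Layers

Divide $K$ into $\Gamma^2$ consecutive blocks, each with at most $2k/\Gamma^2$ terminals. Scan the blocks in order, maintaining a set $L$ that is initially empty. For each block $B$ compute
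$$T_B=\operatorname{cl}(B,V_{\le\max B}).$$
If $T_B\setminus L$ contains at least $q/8$ terminals, *select* $B$ and replace $L$ by $L\cup T_B$.

Let $\emptyset=L_0\subset L_1\subset\dots\subset L_h$ be the successive values of $L$, and put $L_{h+1}=V$. *Layer $j$* is the set $V_j=L_j\setminus L_{j-1}$. Let $S$ be the union of the selected blocks. Then
$$h\le8k/q\le32g^2,\qquad (h+1)|S|\le k/(2\Gamma). \tag{2}$$
By Lemma 4(b), for $j\le h$ the set $L_j$ is tight for the union of the first $j$ selected blocks.

**Lemma 9.** If $u\in V_j\cap(K\setminus S)$, then $C_u\subseteq L_j$ and $|C_u\cap K\cap V_j|<q/8$.

*Proof.* By Lemma 4(a), $u\in T_B$ implies $C_u\subseteq T_B$. This gives the first claim.

Now let $B$ be the block containing $u$. When $B$ was scanned, all vertices of $L$ preceded $u$, so $L\subseteq L_{j-1}$. Since $B$ was not selected, $T_B\setminus L$ contained fewer than $q/8$ terminals. ∎

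The *layer of a hyperedge* $e$ is the least $j$ with $e\subseteq L_j$. Define a hypergraph $\hat H$ on $V\cup\{\bot\}$ as follows. Replace each hyperedge $e$ of layer $j$ by $e\cap V_j$, and add $\bot$ to it if $e$ meets $L_{j-1}$. Hyperedges keep their names and weights.

A path in $\hat H$ that does not visit $\bot$ stays in one layer and uses only hyperedges of that layer. It is also a path in $H$.

### 4.2 The main loop

We maintain:

- a scale $\theta$;
- a set $D$ of *suspended* hyperedges;
- a set $A$ of *active* terminals and a set of *waiting* terminals;
- for each such terminal $v$, a *witness* $Z_v\ni v$ that lies in the layer of $v$ and contains at most $s$ terminals.

Initially $\theta$ is the least power of two that is at least $\max(1,w(E))$. Also $D=\emptyset$, $A=K\setminus S$, $Z_v=\{v\}$, and no terminal is waiting. Repeatedly perform the first applicable step.

1. If $\theta=1/4$, stop with outcome **small**.
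2. If $|A|<k/(4\ell)$, abandon the active terminals, make the waiting terminals active, and halve $\theta$.
3. Perform a *run*, described below.

A run either stops the loop, with outcome **merged** or **escaped**, or ends in a *setback*. A setback may change $D$, and it moves at least $4k/s$ terminals from active to waiting.

There are at most $\ell$ scales, so there are at most $I$ setbacks. At most $k/4$ terminals are abandoned, so in outcome **small** we have $|A|\ge k/2$.

### 4.3 A run

A run starts with the set of *holders* $R=A$ and retires holders in rounds. Write $\rho=|R|$. As soon as $\rho<16k/s$, it stops with outcome **merged**.

In a round, give the holders distinct $\ell$-bit labels, all starting with 0. For each bit position compute a maximum flow in $\hat H-D$. Holders with bit 0 are sources, each fed by an arc of capacity $\theta$. Holders with bit 1, and $\bot$, are sinks of unlimited capacity. Paths stop at the first sink they visit.

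**Case 1: some flow has value at least $\theta\rho/(64\ell)$.**

At least half of this flow goes to one kind of sink, either $\bot$ or the holders. Let $A'$ consist of the sources that send at least $\theta/(256\ell)$ to that kind. Since each source sends at most $\theta$, we have $|A'|\ge\rho/(256\ell)$.

If that kind is $\bot$, stop with outcome **escaped**. Otherwise retire $A'$. We call this a *path round*.

**Case 2: all the flows have smaller value.**

Let $F$ be the set of hyperedges in the $\ell$ corresponding minimum cuts. Then $w(F)\le\theta\rho/64$, and at most $\rho/64$ holders have their source arc in any of these cuts.

The other holders lie in distinct components of $\hat H-D-F$, because their labels differ. These components avoid $\bot$, because of the first bit. At most $k/s\le\rho/16$ components contain more than $s$ terminals. So there is a set $R'$ of at least $7\rho/8$ holders $v$ in distinct components $M_v$, each inside one layer and containing at most $s$ terminals.

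Build the following *hub network*, of size $O(p')$.

- For $v\in R'$, take Lawler's network of the component $M_v$, with a source arc of capacity $\theta$ into $v$.
- For each $e\in F$, add a node $t_e$ with an arc of capacity $qw_e$ to the sink.
- If $e\in F$ meets $M_v$ in $\hat H$, add a node $(v,e)$. It has infinite arcs from the vertices of $e\cap M_v$, and an arc of capacity $w_e$ to $t_e$.

Compute a maximum flow $\varphi$, and let $\varphi_v(e)\le w_e$ be the flow from $(v,e)$ to $t_e$. We say that $e$ *receives* this flow, as opposed to flow passing *through* a hyperedge inside some $M_v$. A holder in $R'$ is *stuck* if it sends less than $\theta$.

**Case 2a: fewer than $\rho/4$ holders are stuck.**

Scan the holders that send $\theta$, of which there are at least $\rho/2$. Call $e$ *full* once it receives at least $w_e$ from the holders *kept* so far. Retire $v$ if it sends at least $\theta/2$ to full hyperedges, and keep it otherwise.

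Each kept holder sends more than $\theta/2$ to hyperedges that are not yet full. Each $e$ receives less than $2w_e$ in this way. So at most $4w(F)/\theta\le\rho/16$ scanned holders are kept, and at least $\rho/4$ retire. We call this a *hub round*.

**Case 2b: at least $\rho/4$ holders are stuck.**

This is a setback; let it be the $i$-th overall. Let $\Sigma$ be the set of nodes reachable from the source in the residual network, and let $F^*=\{e:t_e\in\Sigma\}$. Each $e\in F^*$ receives exactly $qw_e$, so
$$w(F^*)\le\theta k/q. \tag{3}$$
Perform these steps and end the run.

1. Move each stuck $v$ from active to waiting, with new witness $Z_v=M_v\cap\Sigma$.
2. Add $F^*$ to $D$. Store $\varphi$ as the *certificate* of the hyperedges in $F^*$.
3. Replace each earlier stored flow by a maximum subflow that passes through no hyperedge of $F^*$. This takes one maximum flow, with the old flow values as capacities.
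4. *Restore*, that is, remove from $D$, every $e$ that now receives less than $(1-\frac{i}{2I})qw_e$ in its certificate.

A run has $O(\ell^2)$ rounds. The layers, the runs and the certificate updates therefore use $\Gamma^2+O(I\ell^3+I^2)$ maximum flows in total, each of size $O(p')$.

### 4.4 The invariant

By construction, no stored flow passes through a hyperedge of $D$. Each $e\in D$ receives at least $qw_e/2$ in its certificate, of which at most $w_e$ comes from any one terminal.

**Lemma 10.** Every active terminal $v$ satisfies $\delta_{\hat H-D}(Z_v)\le3\theta$.

*Proof.* This is trivial at the first scale.

Consider a witness just created in a setback at scale $\theta'$. Arcs leaving $\Sigma$ are saturated, and arcs entering $\Sigma$ carry no flow. The part of the hub network belonging to $v$ receives less than $\theta'$, all through its source arc. So the arcs leaving $\Sigma$ from this part have total capacity less than $\theta'$.

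Every hyperedge of $\hat H-D-F^*$ split by $Z_v$ contributes such an arc of capacity $w_e$. This arc is $e^-\to e^+$ if $e\notin F$, and $(v,e)\to t_e$ if $e\in F\setminus F^*$. Thus after step 2 the witness has cut value less than $\theta'$.

This value can grow only when hyperedges are restored. In a setback at scale $\theta'$, step 3 reduces the stored flows by at most $Iw(F^*)$ in total. Each restored $e$ lost at least $qw_e/(2I)$ in that same setback, since it met the previous threshold. By (3), the restored weight is at most $2I^2\theta'k/q^2$.

An active terminal at scale $\theta$ obtained its witness at scale $2\theta$. Its cut value is therefore at most $2\theta+4I^3\theta k/q^2\le3\theta$, by (1). ∎

For an active terminal $u$ in layer $j$, let $D_j$ be the set of suspended hyperedges of layer $j$, and put
$$E_u=E[L_j]\setminus D_j.$$
Note that $E_u$ contains all hyperedges of lower layers, including suspended ones.

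**Lemma 11.** Every active terminal $u$ satisfies
$$\delta_{E_u}(Z_u)\le3\theta,\qquad\delta_{E_u}(C_u\cup Z_u)\le6\theta.$$
If $\theta=1/4$, then $C_u\subseteq Z_u$.

*Proof.* Since $Z_u\subseteq V_j$, we have $\delta_{E_u}(Z_u)=\delta_{\hat H-D}(Z_u)\le3\theta$.

Let $X=C_u\cup Z_u$ and $\eta=w(E[C_u]\cap D_j)$. Since $C_u\subseteq L_j$, Lemma 5 gives
$$\delta_{E_u}(X)\le\delta_{E_u}(Z_u)+\eta. \tag{4}$$

By Lemma 9, $X$ contains at most $q/8+s$ terminals of layer $j$. Each $e\in E[C_u]\cap D_j$ therefore receives at least $(3q/8-s)w_e\ge2Iw_e$ in its certificate from terminals outside $X$.

These flow paths end in $X$ and pass only through hyperedges of $E_u$. Each of them thus passes through a hyperedge of $E_u$ split by $X$. There are at most $I$ stored flows, so $2I\eta\le I\delta_{E_u}(X)$. Together with (4), this gives $\delta_{E_u}(X)\le2\delta_{E_u}(Z_u)$.

If $\theta=1/4$, then $\delta_{E_u}(Z_u)=0$ by integrality. Hence $\delta_{E_u}(X)=\eta=0$, and (4) is an equality. Lemma 5 gives $C_u\subseteq Z_u$. ∎

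### 4.5 Sampling a grouping

For each outcome we specify a fixed set $A^*$ of active terminals and a random grouping that covers at least half of $A^*$. We also give a bound $\beta$, valid for every $u\in A^*$, on the expected number of groups split by $C_u$.

#### Outcome small

Take $A^*=A$ and divide it into at most $k/\Gamma$ groups of size at most $2\Gamma\le k/\Gamma$. By Lemma 11, $C_u$ contains at most $s$ terminals. So we may take $\beta=s$.

#### Outcome escaped

Take $A^*=A'$, so that $|A^*|\ge k/(16\ell s)$.

For each $1\le i\le h$, compute a maximum flow $\psi_i$ in $H$ from the first $i$ selected blocks to $V\setminus L_i$. By tightness its value is $\delta(L_i)$. It therefore saturates every hyperedge split by $L_i$, and each of its paths uses hyperedges of $E[L_i]$ until its last one.

Each $v\in A^*$ chooses one of its flow paths to $\bot$, with probability proportional to weight. If $v$ is in layer $i$, the last hyperedge $e$ of this path is split by $L_{i-1}$. Next $v$ chooses a path of $\psi_{i-1}$ ending with $e$, again proportionally to weight. The start of that path is a terminal of $S$, which we call the *anchor* of $v$. The two paths together join $v$ to its anchor.

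Classify the terminals of $A^*$ by layer and anchor. Divide each class into as few groups of size at most $2\Gamma$ as possible. By (2), there are at most $k/\Gamma$ groups.

The first paths use each hyperedge $f$ at most $256\ell w_f/\theta$ times in expectation. This applies in particular to their last hyperedges. Since $\psi_i$ saturates those hyperedges, the same bound holds for the second paths drawn from any one $\psi_i$. The total expected use of $f$ is thus at most $256\ell(h+1)w_f/\theta$.

Let $u\in A^*$ be in layer $j$. Groups in higher layers are disjoint from $C_u$. Terminals in layers at most $j$ use only hyperedges of $E_u$. A group split by $C_u$ either meets $Z_u$, or has a member separated from its anchor by $C_u\cup Z_u$. By Lemma 11, we may take
$$\beta=s+O(\ell(h+1))=O(\ell g^2).$$

#### Outcome merged

Take $A^*=A$, so that $|A^*|\ge k/(4\ell)$, and replay the last run.

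Each holder carries a *bag*, initially containing only itself. Retiring holders pass their bags on as described below, one delivery at a time. Whenever a holder's bag reaches size at least $g$, its contents become a group and the bag is emptied.

*In a path round*, a retiring holder chooses one of its flow paths to a holder, proportionally to weight, and sends its bag along it. A hyperedge $f$ is used at most $256\ell w_f/\theta$ times in expectation.

*In a hub round*, draw $J=\lceil\ell w(F)/\theta\rceil$ independent *hubs* from $F$, each with probability proportional to weight. Since $w(F)\ge\theta$, we have $J\le2\ell w(F)/\theta$. Ignore hubs whose hyperedge is not full. Then proceed as follows.

- A retiring holder $v$ accepts each hub $e$ independently with probability $\varphi_v(e)/w_e$. It sends its bag to the first hub it accepts, along a random path of $\varphi$ from $v$ to $e$.
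- Each hub $e$ pools its bags and delivers the pool to one kept holder. It does so backwards along a random path among those that $e$ receives from kept holders.

Paths are again chosen proportionally to weight. One geometric random variable for each pair $(v,e)$ with $\varphi_v(e)>0$ suffices to implement acceptance, so the round takes near-linear time.

A retiring holder accepts each draw with probability at least $\theta/(2w(F))$. It therefore finds a hub except with probability $e^{-\ell/2}$. Each hub is accepted by at most $q$ holders in expectation, and so by at most $2q$ with high probability.

The expected uses in a hub round are as follows.

- A path of weight $x$ from a retiring holder is used with probability at most $2x/\theta$.
- A hyperedge $e$ is drawn as a hub at most $2\ell w_e/\theta$ times in expectation.
- A path of weight $x$ from a kept holder to a full hyperedge $e$ is chosen with probability at most $x/w_e$ per draw of $e$. It is thus used at most $2\ell x/\theta$ times in expectation.

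Summing over the $O(\ell^2)$ rounds, every hyperedge $f$ is used $O(\ell^3)w_f/\theta$ times in expectation.

Groups have size between $g$ and $3qg\le k/g$, so there are at most $k/g$ of them. Fewer than $g\cdot16k/s=k/(8\ell)\le|A^*|/2$ terminals remain in bags at the end.

Terminals that travel together are never separated afterwards. Each use of a hyperedge therefore serves at most one group. Moreover, the members of a group are connected by the hyperedges used for it, and these are unsuspended hyperedges of the group's layer. Hence, for $u\in A^*$ in layer $j$, any fixed set $Y\subseteq L_j$ splits $O(\ell^3)\delta_{E_u}(Y)/\theta$ groups in expectation.

A group split by $C_u$ is split by $C_u\cup Z_u$, or is split by $Z_u$, or lies inside $Z_u$. At most $s/g=128\ell$ groups lie inside $Z_u$. By Lemma 11, we may take $\beta=O(\ell^3)$.

### 4.6 Proof of Proposition 7

Sample $\ell$ independent groupings as above. Let $K'$ be the set of terminals covered at least $\ell/4$ times. Each sample covers half of $A^*$, so $|K'|\ge|A^*|/3$.

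Fix $u\in A^*$. A sample has more than $16\beta$ groups split by $C_u$ with probability at most $1/16$. With high probability this happens in fewer than $\ell/4$ samples. So every $u\in K'$ is covered by a sample with at most $16\beta$ split groups.

From each sample produce $O(\beta\ell)$ groupings, each by keeping every group independently with probability $1/(32\beta)$. For a sample as in the previous paragraph, each of these is good for $u$ with probability at least $1/(64\beta)$. With high probability, one of them is good for $u$.

There are $O(\beta\ell^2)$ groupings in total. In outcome **merged**, all the requirements hold with $(a,b)=(g,\ell^6)$. In the other two outcomes they hold with $(a,b)=(\Gamma,g^3)$. The cost is at most $\Gamma^3p'$. ∎

## 5. From ordered cuts to Gomory–Hu trees

### 5.1 Single-source cuts

Fix $r\in U$. For $v\in U\setminus\{r\}$, put $S_v=\operatorname{cl}(\{v\},V\setminus\{r\})$. By Lemma 4, $v\in S_u$ implies $S_v\subseteq S_u$. If $v\notin S_u$ and $u\notin S_v$, the two sets are disjoint.

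**Lemma 12.** The laminar family $\{S_v\}$ can be found with high probability using $O(\ell^2)$ ordered cuts computations on instances of size $O(p')$.

*Proof.* Multiply all weights by $|V|$, and join every other vertex to $r$ by an edge of weight 1. Now $S_v$ is the unique minimum cut containing $v$ and avoiding $r$. Let $\lambda(v)$ be its new value.

Maintain upper bounds $\mu(v)\ge\lambda(v)$, initially infinite. In each round, do the following.

1. Choose $i\in\{1,\dots,\ell\}$ uniformly, and sample each terminal other than $r$ with probability $2^{-i}$.
2. Order the unsampled vertices other than $r$ first, then the sampled terminals by increasing $\mu$, and then $r$.
3. Compute $C_u$ for the sampled terminals. Lower each $\mu(v)$ to the least value of a computed cut containing $v$, if that is smaller.

Fix a threshold $\tau$ and let $W=\{v:\lambda(v)\le\tau<\mu(v)\}$. Say that $u\in W$ *succeeds* if it is the only sampled member of $S_u\cap W$.

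If $u$ succeeds, every other sampled $v\in S_u$ has $\lambda(v)\le\tau$ and $v\notin W$. Thus $\mu(v)\le\tau<\mu(u)$. It follows that $C_u=S_u$, and all of $S_u\cap W$ leaves $W$.

The sets $S_u$ of successful terminals are disjoint. Put $n_u=|S_u\cap W|$. By considering the $i$ with $2^{i-1}\le n_u<2^i$, we see that $u$ succeeds with probability at least $1/(6\ell n_u)$. So a round removes at least $|W|/(6\ell)$ members of $W$ in expectation. After $O(\ell^2)$ rounds, $W$ is empty with high probability for every threshold $\tau\in\{\lambda(v)\}$. Then $\mu=\lambda$.

Finally, compute ordered cuts once more with all terminals sampled. Among terminals sharing the same set $S_u$, let $u$ be the last. Every terminal of $S_u$ with a different set has strictly smaller $\lambda$, by uniqueness. So $C_u=S_u$. We return the sets $C_u$ whose value is $\lambda(u)$. ∎

### 5.2 Proof of Theorem 1

We use the classical Gomory–Hu procedure, which is valid for every symmetric submodular function [GH61, GR95]. It maintains a tree whose nodes partition $V$. A step chooses two terminals in one node and contracts each component of the tree minus that node. It then splits the node along any minimum cut between the two terminals in the contracted instance. The two halves are joined by an edge of that cut's value, and each neighbour is reattached to its side. When every node contains exactly one terminal, the result is a Gomory–Hu tree.

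Consider a node with $k\ge2$ terminals. Choose a random pivot $r$ among them and apply Lemma 12 to the contracted instance. Among the sets $S_v$ containing at most $k/2$ terminals, take the maximal ones. They are disjoint, so splitting them all off is a sequence of valid steps.

**Depth.** For any two terminals, their smallest minimum cuts against each other are disjoint by Lemma 4(c). One of these cuts therefore contains at most $k/2$ terminals. So at least $(k-1)/2$ terminals are split off in expectation, and at least $(k-1)/4$ with probability at least $1/3$. Try $O(\ell)$ pivots and use the best. With high probability the recursion has depth $O(\ell)$.

**Size.** Each level has $O(n)$ vertices in total. We discard one-vertex hyperedges and merge parallel two-vertex hyperedges.

A hyperedge inside a split-off set passes unchanged to one subproblem. Otherwise, suppose $e$ meets $t$ split-off sets, in $a_1,\dots,a_t$ vertices, and has $a_0$ other vertices. Its images have sizes $a_1+1,\dots,a_t+1$ and $a_0+t$, and
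$$\sum_{i=1}^t(a_i-1)+(a_0+t-2)=|e|-2.$$
So $\sum_e(|e|-2)$ never grows. Hyperedges with at least three vertices therefore have total size $O(p)$ at each level.

After merging, there are $O(n)$ two-vertex images joining a vertex of a split-off set to its new outside vertex. Each hyperedge has at most one other two-vertex image. The number of two-vertex hyperedges thus grows by $O(p)$ per level.

Every level consequently has size $O(p\ell)$. By Lemma 12 and Theorem 3, the total cost is $p\Lambda$, after absorbing powers of $\ell$ into $\Lambda$. All finite flow capacities are half-integers bounded by a polynomial in $p$. Directed maximum flow on $m'$ arcs with such capacities takes deterministic time $m'p^{o(1)}$ [vdB+23]. ∎

### 5.3 Proof of Corollary 2

For each edge $f$ and each endpoint $v$ of $f$, let $x_{v,f}$ be $v$ itself if $v$ is a terminal, and a new vertex otherwise. Represent the edge $f=uv$ by the hyperedge $\{x_{u,f},x_{v,f}\}$. Represent each non-terminal $v$ by the hyperedge $\{x_{v,f}:f\ni v\}$. Give each hyperedge the capacity of the element it represents.

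A set of elements separates two terminals exactly when the corresponding hyperedges do. The hypergraph has size $O(m)$, so Theorem 1 applies. ∎
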